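\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\sm{\setminus}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\vol{\operatorname{vol}}
\def\HH{\mathcal H}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The Complex Standard Map]{Homoclinic Points of the Complex
Standard Map and the Equality $J=J^*$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Chirikov standard map as a holomorphic automorphism of
$\C^2$, for an arbitrary parameter $k\neq 0$. Its forward and backward
Julia sets turn out to be the same set $J$. The transverse homoclinic
points of any saddle are dense in $J$, and so are the saddles
themselves. The map is topologically mixing on $J$.

This answers the question whether $J=J^*$ for the standard map, with no
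assumption of hyperbolicity. Moreover, $J$ is very large. On the
complexified torus its complement has finite volume, which tends to zero
as $k\to\infty$, and it can only consist of rotation domains of rank
one. In particular, there are no wandering domains.
\end{abstract}

\maketitle

\section{Introduction}

Polynomial H\'enon maps of $\C^2$ have a well developed iteration
theory. Let $K^+$ and $K^-$ be the sets of points with bounded forward
and backward orbits, and put $J^\pm:=\partial K^\pm$ and
$J:=J^+\cap J^-$. Bedford and Smillie \cite{BS2} showed that the stable
manifold of any saddle is dense in $J^+$ and that the unstable manifold
is dense in $J^-$. The closure $J^*$ of the set of saddles is also the
closure of the set of transverse homoclinic points of any one of them,
and the dynamics on $J^*$ is topologically mixing \cite{BS3,BLS}.

One always has $J^*\subset J$, and it is a basic question for which maps
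the two sets agree. Equality is the two-dimensional counterpart of the
theorem of Fatou and Julia that repelling cycles are dense in the Julia
set. It has been established under additional hypotheses, such as
hyperbolicity \cite{BS1}, or a dominated splitting together with strong
dissipation \cite{LP}.

Much less is known about the best known conservative map of all, the
{\em standard map}
\[
(z,p)\mapsto (z+p+k\sin z,\;p+k\sin z).
\]
It is transcendental, so the Green functions on which the polynomial
theory rests are not available. Gelfreich, Lazutkin, Sim\'o and Tabanov
\cite{GLST} and Lazutkin and Sim\'o \cite{LS} explored its complex
separatrices and homoclinic points, largely by experiment, and Igotti
and Lazutkin \cite{IL} gave a numerical method for verifying individual
complex homoclinic points. Shudo, Ishii and Ikeda \cite{SII} explain
chaotic quantum tunnelling by density and transitivity on the Julia set;
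see \cite{Shudo} for a recent survey. The standard map is one of their
main models, but the theorems they use cover only polynomial maps.

In this paper, we prove these properties for the standard map, together
with the equality $J=J^*$. For every $k\in\C\sm\{0\}$ we show that
\[
J^+=J^-=J=J^*,
\]
that the transverse intersections of $W^u(p)$ with $W^s(q)$ are dense in
this set for any two saddles $p$ and $q$, and that the map is
topologically mixing on it (Theorems~\ref{ThmOneJulia},
\ref{ThmHomoclinic} and~\ref{ThmMixing}). For real $k$, the set $J$
contains every rotational invariant circle, so these circles lie in the
closure of the complex homoclinic tangle.

We also find that little room is left outside of $J$. On the
complexified torus $\C^2/(2\pi\Z)^2$, the points which do not escape
form a set of finite volume, and this volume is $O(\log|k|/|k|)$ as
$k\to\infty$ (Theorem~\ref{ThmVolume}). Every Fatou component is
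periodic, and an iterate acts on it as an irrational element of a circle
action (Theorem~\ref{ThmFatou}). We do not know whether such components
ever occur, so we do not claim that $J$ is all of $\C^2$.

The closest earlier work is that of Arosio, Benini, Forn{\ae}ss and
Peters on transcendental H\'enon maps, a class which contains the
standard map. They showed that all such maps have periodic points,
escaping points and infinite entropy, and they constructed examples with
wandering domains and an example with a dense stable manifold
\cite{ABFP1,ABFP2,ABFP3}. Dense orbits and dense periodic points are
known for Baire generic volume preserving automorphisms \cite{FS,AL}.
These results do not give density of saddles or transitivity for the
standard map, and to our knowledge neither was known for any value
of $k$.

Our proof replaces potential theory by volume. Since the Jacobian is
$1$, an open set cannot move far from the real plane without being
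stretched, and then a part of positive volume escapes. Almost every
point which escapes forwards also escapes backwards. Such a point has a
stable and an unstable curve. These curves are distinct, and they are
limits of the invariant manifolds of any saddle, which must therefore
cross nearby.

\section{Notation and Background}

Fix $k\in\C\sm\{0\}$. In the coordinates $z$ and $w=z-p$, the standard
map is
\[
F(z,w):=(f(z)-w,\,z),\qquad f(z):=2z+k\sin z .
\]
We write $F^n(x)=(z_n,z_{n-1})$ for $n\in\Z$, so that
\begin{equation}\label{EqRec}
z_{n+1}+z_{n-1}=f(z_n),
\end{equation}
and we call $y_n:=|\Im z_n|$ the {\em heights} of the orbit. The map $F$
has Jacobian $1$ and commutes with $x\mapsto -x$. The involution
$R(z,w):=(w,z)$ satisfies $RFR=F^{-1}$. Both $F$ and $R$ descend to
$X:=\C^2/(2\pi\Z)^2\cong(\C^*)^2$ and preserve the Euclidean volume.

Let $K^\pm$ be the set of points whose heights stay bounded as
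$n\to\pm\infty$. Let $\Omega^\pm$ be the set of points where this holds
uniformly on a neighborhood, and let $J^\pm$ be its complement. We will
see that $J^\pm=\partial K^\pm$, as for polynomial maps. The escaping
points that we use are those in the Borel sets
\[
I^+:=\{x\colon y_{n+1}\geq 2y_n\geq 2\mbox{ for all large $n$}\},
\qquad I^-:=R(I^+).
\]
Clearly $I^\pm\subset J^\pm$. All these sets are invariant under
$F^{\pm1}$ and under $(2\pi\Z)^2$, and we use the same symbols for their
images in $X$.

A {\em saddle} is a hyperbolic periodic point, in $\C^2$ or in $X$. The
fixed points $(0,0)$ and $(\pi,\pi)$ have traces $2+k$ and $2-k$, which
cannot both lie in $[-2,2]$. So one of them is a saddle; we call it
$p_0$. The unstable manifold of a saddle $p$ of period $M$ has an entire
parametrization $\gamma$ with $F^M(\gamma(t))=\gamma(\lambda t)$, where
$|\lambda|>1$. Moreover,
\begin{equation}\label{EqManifoldsInJ}
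W^u(p)\subset J^-\qquad\mbox{and}\qquad W^s(p)\subset J^+ .
\end{equation}
Indeed, a local bound for $\Im z_n$ gives a bound for the gradient of
$z_n$, so $DF^{-n}(x)$ stays bounded as $n\to\infty$ if $x\in\Omega^-$.
At a point of $W^u(p)$, these matrices have determinant $1$ and contract
a vector to $0$, so they are unbounded. The second inclusion follows by
applying $R$.

We will need two classical theorems. The first consists of the
inclination lemma and the Birkhoff--Smale theorem \cite[Chapter~6]{KH},
and the second is due to Bochner and Montgomery \cite[Chapter~V]{MZ}.

\begin{theorem}[Transverse Intersections]\label{ThmSmale}
Let $p$ be a hyperbolic fixed point of a diffeomorphism $G$. If a disk
$\Delta$ of the same dimension as $W^u(p)$ meets $W^s(p)$ transversely,
then every compact disk in $W^u(p)$ is the $C^1$-limit, as $n\to\infty$,
of disks contained in $G^n(\Delta)$. Every transverse homoclinic point
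of $p$ is a limit of hyperbolic periodic points.
\end{theorem}

\begin{theorem}[Compact Groups]\label{ThmLie}
A compact group which acts continuously and effectively by smooth
diffeomorphisms on a connected manifold is a Lie group, and the action
is smooth.
\end{theorem}

We write $D(\zeta,r)$ for the open disk of radius $r$ around $\zeta$. If
$g$ is holomorphic and $|g'-c|\leq|c|/2$ on $D(\zeta,r)$ for some
$c\neq0$, then
\begin{equation}\label{EqUnivalent}
|g(a)-g(b)|\geq\tfrac12|c|\,|a-b|
\quad\mbox{and}\quad
g(D(\zeta,r))\supset D\big(g(\zeta),\tfrac12|c|r\big).
\end{equation}

A {\em horizontal disk} over $D(\zeta,r)$ is the graph
$H=\{(z,\phi(z))\}$ of a holomorphic function
$\phi\colon D(\zeta,r)\to\C$ with $|\phi'|\leq4$. Its {\em center} is
$(\zeta,\phi(\zeta))$, its {\em radius} is $r$, its {\em height} is
$|\Im\zeta|$, and its {\em values} are those of $\phi$. Note that
$F(H)=\{(g(z),z)\}$ with $g:=f-\phi$.

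Put $\Lambda(z):=\frac12|k|e^{|\Im z|}$, and fix $Y_0\geq10$ such that
\[
\Lambda(z)\geq2000(1+|k|)\qquad\mbox{whenever }|\Im z|\geq Y_0-1 .
\]
For $|k|\geq1$ we take $Y_0=10$.

\begin{lemma}[Stretching and Aiming]\label{LemStretch}
Let $H$ be a horizontal disk with center $(\zeta,\omega)$, radius $r$
and height $Y$, and let $\Lambda:=\Lambda(\zeta)$.
\begin{enumerate}
\item[(a)] If $r\leq1/4$ and $Y\geq Y_0-1$, then $|g'-c|\leq|c|/2$ for a
constant $c$ with $|c|=\Lambda$. Hence $F(H)$ contains a horizontal disk
with center $F(\zeta,\omega)$, radius $r\Lambda/2$ and slope at most
$2/\Lambda$.
\item[(b)] If $r\geq4$, $Y\geq Y_0$ and
$\Lambda/2\leq|\zeta'-2\zeta+\omega|\leq2\Lambda$, then $F(H)$ contains
a horizontal disk over $D(\zeta',\Lambda/20)$ with values in
$D(\zeta,4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may assume that $\Im\zeta>0$. Let
$E(z):=\frac{ik}2e^{-iz}$. In the upper half plane we have
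$|E(z)|=|E'(z)|=\Lambda(z)$, while $k\sin z-E(z)$ and its derivative are
bounded by $|k|$. In case (a), it follows that
\[
|g'(z)-E'(\zeta)|\leq(e^{1/4}-1)\Lambda+6+|k|\leq\Lambda/2 .
\]
By (\ref{EqUnivalent}), the graph of $g^{-1}$ contains the required
disk.

In case (b), there is a point $z^*$ with $E(z^*)=\zeta'-2\zeta+\omega$,
$|\Re(z^*-\zeta)|\leq\pi$ and $|\Im(z^*-\zeta)|\leq\log2$. Then
$D(z^*,1/4)\subset D(\zeta,4)$ and
\[
|g(z^*)-\zeta'|\leq2|z^*-\zeta|+|\phi(z^*)-\omega|+|k|
\leq24+|k|\leq\Lambda/80 .
\]
Apply (a) to the part of $H$ over $D(z^*,1/4)$. This gives a horizontal
disk over $D(g(z^*),\Lambda/16)$, which contains $D(\zeta',\Lambda/20)$.
\end{proof}

\section{Escaping Orbits}

The first lemma carries McMullen's area argument for the sine family
\cite{McMullen} over to horizontal disks. The theorem after it is an
analog of Schubert's finite area theorem for the sine function
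\cite{Schubert}.

\begin{lemma}[Most Points Escape]\label{LemArea}
Let $H$ be a horizontal disk over $D(\zeta,1/4)$ of height $Y\geq Y_0$.
Then the set of $z\in D(\zeta,1/8)$ with $(z,\phi(z))\notin I^+$ has
area at most $\beta(Y):=32\,Ye^{-Y}/|k|$.
\end{lemma}

\begin{proof}
Call a point {\em $N$-bad} if $y_{n+1}<2y_n$ for some $n$ with
$0\leq n<N$. It suffices to prove the bound for the $N$-bad points, for
every $N$. We do this by induction, for all $H$ at once. There are no
$0$-bad points.

Let $\Lambda:=\Lambda(\zeta)$. By Lemma~\ref{LemStretch}(a), the map $g$
is injective, $|g'|\geq\Lambda/2$, and $G:=g(D(\zeta,1/8))$ is contained
in $D(g(\zeta),\Lambda/5)$. The part of $G$ in the strip
$|\Im v|\leq2Y+1$ has area at most $2Y\Lambda$. Let $G'$ be the rest. If
$g(z)\in G'$, then $(z,\phi(z))$ satisfies $y_1\geq2y_0$, so it is
$(N+1)$-bad only if its image is $N$-bad.

A maximal $1/8$-separated subset of $G'$ has at most $16\Lambda^2$
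points $v$, and the disks $D(v,1/8)$ cover $G'$. By (\ref{EqUnivalent}),
the part of $F(H)$ over each $D(v,1/4)$ is a horizontal disk, and its
height is at least $2Y$. Since $\beta$ is decreasing, the $(N+1)$-bad
points over $D(\zeta,1/8)$ have area at most
\[
\frac4{\Lambda^2}\Big(2Y\Lambda+16\Lambda^2\beta(2Y)\Big)
=\beta(Y)\Big(\frac12+128e^{-Y}\Big)\leq\beta(Y).\qedhere
\]
\end{proof}

\begin{theorem}[Finite Volume]\label{ThmVolume}
The sets $I^+$ and $I^-$ differ by a set of volume zero, and
$X\sm I^+$ has finite volume. There is an absolute constant $C$ such
that $\vol(X\sm I^+)\leq C\log|k|/|k|$ for $|k|\geq2$.
\end{theorem}

\begin{proof}
Let $X_m\subset X$ be the compact set where $|\Im z|,|\Im w|\leq m$, and
put
\[
B:=\{(z,w)\in X\sm I^+\colon|\Im w|\leq|\Im z|\}.
\]
For $Y\geq Y_0$, the set $Y\leq|\Im z|\leq Y+1$ in $\C/2\pi\Z$ is
covered by a bounded number of disks of radius $1/8$ centered in it.
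Apply Lemma~\ref{LemArea} with constant functions $\phi\equiv w$ and
integrate over $w$. We find that the corresponding part of $B$ has
volume $O(Y\beta(Y))$. Summing over $Y=Y_0,Y_0+1,\dots$ gives
\begin{equation}\label{EqTail}
\vol(B\sm X_{Y_0})\leq C_1/|k|
\end{equation}
with an absolute constant $C_1$. In particular, $B$ has finite volume.

For $x\in I^-$, let $n(x)$ be the largest integer such that
$y_{j-1}\geq2y_j\geq2$ for all $j\leq n(x)$. It exists because these
inequalities cannot hold for all $j\in\Z$. Since $n(F(x))=n(x)-1$, the
set $I^-$ is the disjoint union of the sets $F^n(S)$, $n\in\Z$, where
$S:=\{x\in I^-\colon n(x)=0\}$. For every set $A$ of finite volume,
\[
\sum_n\vol(S\cap F^{-n}(A))=\sum_n\vol(F^n(S)\cap A)\leq\vol(A).
\]
Hence the orbit of almost every $x\in S$ visits each of the sets
$B\cup X_m$, $m=1,2,\dots$, only finitely often.

On the other hand, suppose that $x\notin I^+$. Either $y_n\geq y_{n-1}$
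for infinitely many $n>0$, and the orbit visits $B$ infinitely often; or
the heights eventually decrease, and the forward orbit stays in some
$X_m$. Therefore $S\sm I^+$ has volume zero, and so does $I^-\sm I^+$.
Applying $R$ gives the same for $I^+\sm I^-$. Up to volume zero,
$X\sm I^+$ is thus contained in $B\cup R(B)$, which has finite volume.

Now let $|k|\geq2$, so that $Y_0=10$. By (\ref{EqTail}), the part of
$X\sm I^+$ outside of $X_{10}$ has volume at most $2C_1/|k|$. By
invariance, so does the part outside of $F^{-1}(X_{10})$. On
$X_{10}\cap F^{-1}(X_{10})$, equation (\ref{EqRec}) gives
$|\Im(k\sin z)|\leq40$. So $v=\sin z$ lies in a fixed bounded set and in
a strip of width $80/|k|$. The sine is two-to-one on $\C/2\pi\Z$ and
multiplies area by $|1-v^2|$. The integral of $1/|1-v^2|$ over the
possible $v$ is $O(\log|k|/|k|)$, which proves the last claim.
\end{proof}

The next step uses the Jacobian in a different way. It prevents an open
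set from becoming very small when it reaches a great height.

\begin{theorem}[One Julia Set]\label{ThmOneJulia}
We have $J^+=J^-$. Every neighborhood of a point in this set meets
$I^+\cap I^-$ in a set of positive volume.
\end{theorem}

\begin{proof}
Let $Q\subset\C^2$ be a closed ball of radius at most $1$ centered at a
point of $J^+$. We show that $Q\cap I^+$ has positive volume.

Let $d(x)$ be the distance from $x$ to $\partial Q$, and put
$a_n:=\max_{x\in Q}d(x)y_n(x)$. The sequence $(a_n)_{n\geq0}$ is
unbounded. Given a large $T>\max(a_0,1)$, let $n\geq1$ be the first
index with $a_n\geq T$. Let $x'$ be a point where this maximum is
attained, and put $Y:=y_n(x')$ and $d:=d(x')$. Then $Y\geq T$ and
$d\geq1/Y$.

Since $a_{n-1}\leq a_n=dY$, both $y_n$ and $y_{n-1}$ are at most $2Y$ on
the ball of radius $d/2$ around $x'$. By the gradient estimate for
harmonic functions, on the ball $Q'$ of radius $d/4$ around $x'$ we have
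\[
\|(DF^n)^{-1}\|=\|DF^n\|\leq C_2Y/d\leq C_2Y^2
\]
with an absolute constant $C_2$. The equality holds because $DF^n$ is a
$2\times2$ matrix of determinant $1$. So a segment which starts at
$F^n(x')$ and has length less than $1/(4C_2Y^3)$ pulls back to a curve
which cannot leave $Q'$. For large $T$, it follows that
\[
F^n(Q)\supset D(\zeta,Y^{-4})\times D(\omega,Y^{-4}),
\qquad\mbox{where }(\zeta,\omega):=F^n(x').
\]

Let $w\in D(\omega,Y^{-4})$. By Lemma~\ref{LemStretch}(a), the image of
$D(\zeta,Y^{-4})\times\{w\}$ contains a horizontal disk of radius
$r=|k|e^YY^{-4}/4$. This in turn contains a horizontal disk of radius
$1/4$ and height at least $r-1$. If $T$ is large, then so is $r$, and
Lemma~\ref{LemArea} shows that the set of $z\in D(\zeta,Y^{-4})$ with
$(z,w)\in I^+$ has positive area. By Fubini's theorem, $F^n(Q)\cap I^+$
has positive volume, and hence so does $Q\cap I^+$.

By Theorem~\ref{ThmVolume}, $Q\cap I^+\cap I^-$ has positive volume as
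well. Thus $J^+\subset\overline{I^-}\subset J^-$, and applying $R$ gives
the reverse inclusion.
\end{proof}

From now on, we write $J:=J^+=J^-$ and $\Omega:=\Omega^+=\Omega^-$.

\section{Density of Homoclinic Points}

We first find large horizontal disks in unstable manifolds, using the
reparametrization argument of Brody \cite{Brody}. The same argument
gives a version of Ushiki's theorem that entire maps have no saddle
connections \cite{Ushiki}.

\begin{lemma}[Entire Curves]\label{LemEntire}
Let $\gamma\colon\C\to\C^2$ be holomorphic and non-constant, and write
$z_n(t):=z_n(\gamma(t))$. Suppose that $z_n'\to0$ locally uniformly as
$n\to-\infty$. Then
\begin{enumerate}
\item[(a)] $\bigcup_{n\leq0}F^n(\gamma(\C))$ contains horizontal disks
of arbitrarily large radii;
\item[(b)] $z_n'$ does not tend to $0$ locally uniformly as
$n\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $S:=\{n\in\Z\colon n\leq0\}$. For (b), assume the contrary
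and let $S:=\Z$. In both cases, for every $\rho>0$ the quantity
$(\rho-|t|)|z_n'(t)|$ attains a maximum $L$ over $n\in S$ and
$|t|\leq\rho$, and $L\to\infty$ as $\rho\to\infty$. Let it be attained
at $(n,t_0)$, and put $d:=\rho-|t_0|$ and $a:=|z_n'(t_0)|$, so that
$L=ad$.

On $D(t_0,d/2)$ we have $|z_j'|\leq2a$ for all $j\in S$. By the Schwarz
lemma, $|z_n'-z_n'(t_0)|\leq a/2$ on $D(t_0,d/12)$. By
(\ref{EqUnivalent}), $z_n$ has an inverse branch on a disk $D$ of radius
$L/24$. So every $z_j$ with $j\in S$ becomes a function of $z_n\in D$,
with derivative at most $4$ in absolute value.

Taking $j=n-1$ proves (a). In case (b), we take $j=n\pm1$ and conclude
from (\ref{EqRec}) that $|f'|\leq8$ on $D$. This is impossible for large
$L$, since $|f'(z)|\to\infty$ as $|\Im z|\to\infty$.
\end{proof}

Call a set $W\subset\C^2$ {\em rich} if $F(W)\subset W$ and $W$ contains
horizontal disks of arbitrarily large radii. We have no control over the
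position of these disks, but the dynamics moves them to where we need
them.

\begin{lemma}[Disks in Standard Position]\label{LemPosition}
Let $W$ be rich. Then for every sufficiently large real $T$, the set $W$
contains a horizontal disk over $D(0,T/20)$ with values in
$D(T,3\log T)$.
\end{lemma}

\begin{proof}
We begin with a consequence of Lemma~\ref{LemStretch}(b). There is an
$M_0$ with the following property.
\begin{enumerate}
\item[$(*)$] Let $H$ be a horizontal disk with center $(\zeta,\omega)$
and radius $r$, where $\zeta\in\R$. Suppose that
$M:=|\zeta'-2\zeta+\omega|$ satisfies $M\geq M_0$ and $2\log M\leq r$.
Then $F(H)$ contains a horizontal disk over $D(\zeta',M/20)$ with values
in $D(\zeta,2\log M)$.
\end{enumerate}
Indeed, let $Y:=\log(2M/|k|)$, so that $\Lambda(\zeta+iY)=M$. For large
$M$ we have $Y\geq Y_0$, $Y+4\leq2\log M$ and $6Y\leq M/2$. Passing from
$\zeta$ to $\zeta+iY$ changes $2z-\phi(z)$ by at most $6Y$. So
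Lemma~\ref{LemStretch}(b) applies to the part of $H$ over
$D(\zeta+iY,4)$, and it yields $(*)$.

Next we reach the real axis. The set $W$ contains a horizontal disk of
radius $4$ whose height $Y$ is as large as we please; let
$(\zeta,\omega)$ be its center. Choose the sign in
$\zeta':=2\zeta-\omega\pm i\Lambda(\zeta)$ so that
$Y':=|\Im\zeta'|\geq\Lambda(\zeta)$. By Lemma~\ref{LemStretch}(b), $W$
contains a horizontal disk of radius $4$ with center
$(\zeta',\omega')$, where $|\Im\omega'|\leq Y+4\leq Y'$. Then
\[
|\Im(2\zeta'-\omega')|\leq3Y'\leq\Lambda(\zeta'),
\]
so there is a real $\zeta_0$ at distance $\Lambda(\zeta')$ from
$2\zeta'-\omega'$. A second application of Lemma~\ref{LemStretch}(b)
gives a horizontal disk $H_0\subset W$ with center $(\zeta_0,\omega_0)$
and radius $r_0:=\Lambda(\zeta')/20$, where
$|\Im\omega_0|\leq Y'+4\leq r_0$. We take $Y$ so large that
$40r_0\geq M_0$ and that $2\log(40r)\leq r$ for all $r\geq r_0$.

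Now we construct horizontal disks $H_n\subset W$ with radii
$r_n:=2^nr_0$ and centers $(\zeta_n,\omega_n)$, such that
$\zeta_n\in\R$ and $|\Im\omega_n|\leq r_n$. Given $H_n$, choose a real
$\zeta_{n+1}$ at distance $40r_n$ from $2\zeta_n-\omega_n$. Then $(*)$
provides $H_{n+1}$, with $|\omega_{n+1}-\zeta_n|\leq r_n$. The numbers
$s_n:=|\zeta_n|+|\omega_n|$ satisfy $s_{n+1}\leq3s_n+41r_n$, so
$s_n=O(3^n)=O(r_n^2)$.

Finally, let $T$ be large and let $n$ be minimal with
$r_n\geq3\log T$. Then $s_n=O(\log^2T)$. Apply $(*)$ to $H_n$ with
$\zeta'=T$, so that $M=T+O(\log^2T)$. We obtain a horizontal disk over
$D(T,T/30)$ whose values are $O(\log^2T)$. Apply $(*)$ to this disk with
$\zeta'=0$, so that $M=2T+O(\log^2T)$. The result contains the required
disk.
\end{proof}

We now attach an unstable curve to every point of $I^-$. The
construction is the usual graph transform, which was applied to certain
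escaping orbits of transcendental H\'enon maps in \cite{ABFP2}. The main
point is the last claim.

\begin{lemma}[Unstable Curves of Escaping Points]\label{LemUnstable}
For every $x\in I^-$ there are an injective holomorphic immersion
$\gamma\colon\C\to\C^2$ with $\gamma(0)=x$ and a neighborhood $V$ of $0$
with the following properties:
\begin{enumerate}
\item[(a)] $(z_n\circ\gamma)'\to0$ locally uniformly as $n\to-\infty$;
\item[(b)] $\gamma(V)$ is disjoint from $K^-$;
\item[(c)] for every rich set $W$, the map $\gamma|_V$ is a uniform
limit of holomorphic maps $V\to\C^2$ with images in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u_j:=z_{-j}(x)$ and $\eta_j:=|\Im u_j|$. Choose $N\geq0$ such
that $\eta_j\geq Y_0$ and $\eta_{j+1}\geq2\eta_j$ for all $j\geq N$. Let
$\HH_j$ be the space of horizontal disks over $D(u_j,1/4)$ with
$|\phi-u_{j+1}|\leq4$. It is complete in the supremum distance.

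Let $j>N$ and $H\in\HH_j$. Then $|g(u_j)-u_{j-1}|\leq4$. By
Lemma~\ref{LemStretch}(a), the part of $F(H)$ over $D(u_{j-1},1/4)$ is a
disk $\Gamma_jH\in\HH_{j-1}$, of slope at most $1/2$. If two disks in
$\HH_j$ give $g_1(a)=g_2(b)$, then
\[
\tfrac12\Lambda(u_j)\,|a-b|\leq|g_1(a)-g_1(b)|=|\phi_1(b)-\phi_2(b)| .
\]
So $\Gamma_j$ contracts distances by a factor of at most $1/2$. It
follows that for every $i\geq N$ and any choice of disks $H_j\in\HH_j$,
\begin{equation}\label{EqLimit}
\Gamma_{i+1}\cdots\Gamma_jH_j\longrightarrow U_i
\qquad\mbox{as }j\to\infty,
\end{equation}
where $U_i\in\HH_i$ does not depend on this choice and
$\Gamma_{i+1}U_{i+1}=U_i$. If we choose $H_j$ through $F^{-j}(x)$, we
see that $F^{-i}(x)\in U_i$.

The disks $F^j(U_j)$ increase with $j$, so together they form a simply
connected non-compact Riemann surface. The function $z_{-j}$ maps
$F^j(U_j)$ conformally onto $D(u_j,1/4)$ and sends $x$ to the center,
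and $|dz_{-j-1}|\leq\frac12|dz_{-j}|$ on $F^j(U_j)$. By the Schwarz
lemma, the surface cannot be the unit disk. So it is parametrized by a
map $\gamma$ on $\C$ with $\gamma(0)=x$, and (a) holds. Let $V$ be a
small disk around $0$ with $\gamma(\overline V)\subset F^N(U_N)$. On
$\gamma(V)$ we have $|z_{-j}-u_j|<1/4$ for all $j\geq N$, which
gives~(b).

By (\ref{EqLimit}) and the forward invariance of $W$, claim (c) will
follow once we know that $W$ contains an element of $\HH_{j-1}$ for all
large $j$. Put $\rho_j:=\max(|u_j|,|u_{j-1}|)\,e^{-\eta_j}$. From
(\ref{EqRec}) we get
\[
\rho_{j+1}\leq(3\rho_j+|k|)\,e^{\eta_j-\eta_{j+1}}
\leq(3\rho_j+|k|)\,e^{-\eta_j},
\]
so $\rho_j\to0$. In other words, $u_j$ and $u_{j-1}$ are $o(T)$, where
$T:=\Lambda(u_j)$. By Lemma~\ref{LemPosition}, for large $j$ the set $W$
contains a horizontal disk of radius $4$ with center $(u_j,\omega)$,
where $|\omega-T|<3\log T$. Then
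\[
|u_{j-1}-2u_j+\omega|=(1+o(1))\,\Lambda(u_j).
\]
By Lemma~\ref{LemStretch}(b), $W$ contains a horizontal disk over
$D(u_{j-1},1/4)$ with values in $D(u_j,4)$. This disk belongs to
$\HH_{j-1}$.
\end{proof}

The next two theorems hold both in $\C^2$ and in $X$.

\begin{theorem}[Homoclinic Points Are Dense]\label{ThmHomoclinic}
For any two saddles $p$ and $q$, possibly equal, the transverse
intersection points of $W^u(p)$ and $W^s(q)$ form a dense subset of $J$.
\end{theorem}

\begin{proof}
These points lie in $J$ by (\ref{EqManifoldsInJ}). Let $W\subset\C^2$ be
the union of the images of $W^u(p)$ under all $F^n$, $n\in\Z$. If we
work in $X$, we first lift $W^u(p)$ to an entire curve in $\C^2$. The
unstable parametrization satisfies
$z_{n-M}'(t)=\lambda^{-1}z_n'(t/\lambda)$, so $W$ is rich by
Lemma~\ref{LemEntire}(a). Also $W\subset K^-$. Define $W'$ in the same
way from $W^s(q)$. Then $R(W')$ is rich, since $R(W^s(q))=W^u(R(q))$.

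Fix $x\in I^+\cap I^-$. We show that $W$ and $W'$ have transverse
intersections arbitrarily close to $x$. Let $\gamma^u$ be the curve of
Lemma~\ref{LemUnstable} for $x$, and let $\gamma^s$ be the image under
$R$ of the curve for $R(x)$. Then $(z_n\circ\gamma^s)'\to0$ locally
uniformly as $n\to+\infty$.

We claim that these two curves have different germs at $x$. By the
identity theorem, the germs of smooth complex curves in $\C^2$ form a
Hausdorff space whose components are Riemann surfaces. If the two germs
were equal, then $\gamma^u$ and $\gamma^s$ would define injective
holomorphic maps from $\C$ to the same component $\Sigma$. This surface
is not compact, since it has a non-constant holomorphic map to $\C^2$.
The lifts of our two maps to its universal cover are injective, so this
cover is $\C$ and the lifts are affine. Hence both maps are onto
$\Sigma$, and $\gamma^s$ is an affine reparametrization of $\gamma^u$.
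This contradicts Lemma~\ref{LemEntire}(b) and proves the claim.

In suitable affine coordinates centered at $x$, small pieces of
$\gamma^u$ and $\gamma^s$ are thus the graphs of holomorphic functions
$a$ and $b$ on a disk $D(0,\eps)$, with $a(0)=b(0)$ and $a\not\equiv b$.
By Lemma~\ref{LemUnstable}(c), after shrinking $\eps$ there are
holomorphic functions $a_j\to a$ and $b_j\to b$ whose graphs lie in $W$
and $W'$, respectively. By Lemma~\ref{LemUnstable}(b) and since
$W\subset K^-$, the functions $a_j-a$ have no zeros.

We finish as in \cite[Lemma~6.4]{BLS}. By Hurwitz's theorem, for large
$i$ the function $b_i-a$ has a zero $s_0$ of some finite order $m\geq1$,
as close to $0$ as we wish. Fix such an $i$. Near $s_0$, write
$b_i-a=\psi^m$, where $\psi$ has a simple zero at $s_0$, and write
$a_j-a=\chi_j^m$, where $\chi_j$ has no zeros and $\chi_j\to0$. For
large $j$, the function $\psi-\chi_j$ has a simple zero $s_j$ near
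$s_0$. Since $\psi(s_j)=\chi_j(s_j)\neq0$, this is also a simple zero of
$\psi^m-\chi_j^m=b_i-a_j$. So the graphs of $a_j$ and $b_i$ meet
transversely near $x$. By construction, these graphs are open pieces of
iterates of $W^u(p)$ and $W^s(q)$.

By Theorem~\ref{ThmOneJulia}, $I^+\cap I^-$ is dense in $J$. This proves
the theorem for $p=q=p_0$, because the manifolds of the fixed saddle
$p_0$ are invariant. For general $p$, it shows that some iterate of
$W^u(p)$, and hence $W^u(p)$ itself, meets $W^s(p_0)$ transversely.
Apply Theorem~\ref{ThmSmale} to an iterate of $F$ which fixes $p$: every
compact disk in $W^u(p_0)$ is a $C^1$-limit of disks in $W^u(p)$.
Likewise, every compact disk in $W^s(p_0)$ is a $C^1$-limit of disks in
$W^s(q)$. So the transverse intersections of $W^u(p)$ and $W^s(q)$
accumulate at every transverse homoclinic point of $p_0$.
\end{proof}

\begin{theorem}[Saddles Are Dense and the Map Is Mixing]\label{ThmMixing}
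The set $J$ is the closure of the set of saddles, and
\[
J=\overline{W^u(p)}=\overline{W^s(p)}=\partial K^+=\partial K^-
\]
for every saddle $p$. If $U$ and $V$ are open sets which meet $J$, then
$F^n(U\cap J)$ meets $V$ for all sufficiently large $n$.
\end{theorem}

\begin{proof}
Saddles and their invariant manifolds lie in $J$ by
(\ref{EqManifoldsInJ}). The manifolds are dense in $J$ by
Theorem~\ref{ThmHomoclinic}. So are the saddles, since they accumulate
at all transverse homoclinic points of $p_0$ by Theorem~\ref{ThmSmale}.
Every point of $J$ is a limit both of points in $W^s(p_0)\subset K^+$
and of points in $I^+$, while $\Omega$ is an open subset of $K^+$. Hence
$J=\partial K^+$, and similarly $J=\partial K^-$.

For the last claim, take a transverse homoclinic point of $p_0$ in $U$
and a small disk $\Delta\subset W^u(p_0)\cap U$ around it. Then
$\Delta\subset J$. Since $W^u(p_0)$ meets $V$, Theorem~\ref{ThmSmale}
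shows that $F^n(\Delta)$ meets $V$ for all large $n$.
\end{proof}

\section{Fatou Components and Real Dynamics}

The iterates $F^n\colon X\to X$ form a normal family on $\Omega$, and
they cannot be normal near a saddle. By Theorem~\ref{ThmMixing},
$\Omega$ is therefore the Fatou set in the usual sense. To describe its
components, we use the compact group of limit maps, as Bedford and
Smillie \cite{BS2} did for volume preserving H\'enon maps.

\begin{theorem}[Only Rotation Domains]\label{ThmFatou}
Every component $U$ of $\Omega\subset X$ is periodic. It carries an
effective action $(\Phi_t)_{t\in\R/\Z}$ of the circle by biholomorphic
maps, such that $F^M|_U=\Phi_\alpha$ for some $M\geq1$ and some
irrational $\alpha$.
\end{theorem}

\begin{proof}
Since $\Omega^+=\Omega^-$, the full orbit of every compact subset of $U$
lies in a compact subset of $X$. As $F$ preserves volume, $F^N(U)=U$ for
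some $N\geq1$. By Montel's theorem, the maps $F^{nN}|_U$ with $n\in\Z$
have compact closure $G$ among the holomorphic maps $U\to X$.

Every $h\in G$ has Jacobian $1$, so it is open. A bound for all heights
on a small ball in $U$ holds on the image of this ball under $h$ as
well. Hence $h(U)\subset\Omega\cap\overline U=U$. It follows that $G$ is
a compact abelian group of automorphisms of $U$, where the inverse of
$\lim F^{n_jN}$ is $\lim F^{-n_jN}$. By Theorem~\ref{ThmLie}, its
identity component $G^0$ is a torus and contains some iterate $F^M$. No
iterate of $F$ is the identity on $U$, since it would then be the
identity near $p_0$. So it only remains to exclude that $G^0$ contains a
two-dimensional torus $\mathbb T$.

Such a torus would be generated by two commuting holomorphic vector
fields $\xi_1$ and $\xi_2$ which preserve $\sigma:=dz\wedge dw$. Then
$c:=\sigma(\xi_1,\xi_2)$ is constant. Each of the countably many circle
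subgroups of $\mathbb T$ has a nowhere dense set of fixed points, so
some orbit of $\mathbb T$ is two-dimensional. Let
$\iota\colon\mathbb T\to X$ be the corresponding orbit map.

If $c=0$, then all tangent planes of this orbit are complex lines. The
orbit is then a compact complex curve in $(\C^*)^2$, which is
impossible. If $c\neq0$, then $\int_{\mathbb T}\iota^*\sigma\neq0$, so
$\iota^*$ is injective on $H^1(X,\C)=\C\,dz\oplus\C\,dw$. Since
$F^M\in G^0$, the maps $F^M\circ\iota$ and $\iota$ are homotopic. Hence
$F^M$ acts trivially on $H^1(X,\C)$. But $F$ is homotopic to the linear
map $(z,w)\mapsto(2z-w,z)$, which has infinite order. This contradiction
completes the proof.
\end{proof}

\medskip\noindent
{\sc Invariant circles lie in the homoclinic tangle.}
Let $k$ be real. A real orbit is {\em minimizing} if each of its finite
segments minimizes the action
$\sum_j\big(\frac12(z_{j+1}-z_j)^2-k\cos z_j\big)$ among real sequences
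with the same ends. All orbits on Aubry--Mather sets and on rotational
invariant circles are of this kind \cite{MF}. We claim that {\em every
minimizing orbit lies in $J$}.

Let $x$ be a point on such an orbit, and write
$(v_n,v_{n-1}):=DF^n(x)(0,-1)$. Then $v_0=0$, $v_1=1$ and
$v_{n+1}=f'(z_n)v_n-v_{n-1}$. So $v_{n+1}$ is the determinant of the
Hessian of the action with respect to $z_1,\dots,z_n$, and therefore
$v_n\geq0$ for all $n\geq0$. If $x$ were in $\Omega$, then by
Theorem~\ref{ThmFatou} the matrices $DF^n(x)$ would converge to the
identity along a sequence $n\to\infty$. This would force
$v_{n-1}\to-1$, a contradiction.

Thus every point on a rotational invariant circle is a limit of complex
saddles and of transverse homoclinic points of $p_0$. Any two such
circles, however many others lie between them, have arbitrarily small
complex neighborhoods joined by orbits of every sufficiently large
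length. This holds also for the smallest values of $k$, where the real
map is close to integrable.

\medskip\noindent
{\sc Remark on possible extensions.}
We expect that $\Omega$ is empty for every $k\neq0$, but we have not
proved this for any $k$. By Theorem~\ref{ThmFatou}, what remains is to
exclude an open set filled by invariant circles which all have the same
rotation number. Whenever there is no such set, our results show that
every separatrix is dense in $\C^2$ and that $F$ is topologically mixing
on all of $\C^2$. By Theorem~\ref{ThmVolume}, the closure of a
separatrix in $X$ misses at most a set of finite volume in any case.

The expansion estimates use little about the sine beyond its exponential
behavior in the upper and lower half planes. It seems likely that the
same approach works for other real trigonometric polynomials. The
semistandard map of \cite{GLST} is different, since there the expansion
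is present in only one half plane.

\begin{thebibliography}{ABFP3}

\bibitem[ABFP1]{ABFP1} L.~Arosio, A.~M.~Benini, J.~E.~Forn{\ae}ss and
H.~Peters, {\em Dynamics of transcendental H\'enon maps}. Math. Ann.
{\bf 373} (2019), 853--894.

\bibitem[ABFP2]{ABFP2} L.~Arosio, A.~M.~Benini, J.~E.~Forn{\ae}ss and
H.~Peters, {\em Dynamics of transcendental H\'enon maps II}.
arXiv:1905.11557.

\bibitem[ABFP3]{ABFP3} L.~Arosio, A.~M.~Benini, J.~E.~Forn{\ae}ss and
H.~Peters, {\em Dynamics of transcendental H\'enon maps III: infinite
entropy}. J. Mod. Dyn. {\bf 17} (2021), 465--479.

\bibitem[AL]{AL} L.~Arosio and F.~L\'arusson, {\em Chaotic holomorphic
automorphisms of Stein manifolds with the volume density property}.
J. Geom. Anal. {\bf 29} (2019), 1744--1762.

\bibitem[BLS]{BLS} E.~Bedford, M.~Lyubich and J.~Smillie, {\em
Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy
and laminar currents}. Invent. Math. {\bf 112} (1993), 77--125.

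\bibitem[BS1]{BS1} E.~Bedford and J.~Smillie, {\em Polynomial
diffeomorphisms of $\C^2$: currents, equilibrium measure and
hyperbolicity}. Invent. Math. {\bf 103} (1991), 69--99.

\bibitem[BS2]{BS2} E.~Bedford and J.~Smillie, {\em Polynomial
diffeomorphisms of $\C^2$. II: Stable manifolds and recurrence}.
J. Amer. Math. Soc. {\bf 4} (1991), 657--679.

\bibitem[BS3]{BS3} E.~Bedford and J.~Smillie, {\em Polynomial
diffeomorphisms of $\C^2$. III: Ergodicity, exponents and entropy of the
equilibrium measure}. Math. Ann. {\bf 294} (1992), 395--420.

\bibitem[Br]{Brody} R.~Brody, {\em Compact manifolds and
hyperbolicity}. Trans. Amer. Math. Soc. {\bf 235} (1978), 213--219.

\bibitem[FS]{FS} J.~E.~Forn{\ae}ss and N.~Sibony, {\em The closing lemma
for holomorphic maps}. Ergodic Theory Dynam. Systems {\bf 17} (1997),
821--837.

\bibitem[GLST]{GLST} V.~G.~Gelfreich, V.~F.~Lazutkin, C.~Sim\'o and
M.~B.~Tabanov, {\em Fern-like structures in the wild set of the standard
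and semistandard maps in $\C^2$}. Internat. J. Bifur. Chaos {\bf 2}
(1992), 353--370.

\bibitem[IL]{IL} N.~N.~Igotti and V.~F.~Lazutkin, {\em Existence of
complex homoclinic points}. Regul. Chaotic Dyn. {\bf 5} (2000),
383--400.

\bibitem[KH]{KH} A.~Katok and B.~Hasselblatt, {\em Introduction to the
modern theory of dynamical systems}. Cambridge University Press, 1995.

\bibitem[LS]{LS} V.~F.~Lazutkin and C.~Sim\'o, {\em Homoclinic orbits in
the complex domain}. Internat. J. Bifur. Chaos {\bf 7} (1997), 253--274.

\bibitem[LP]{LP} M.~Lyubich and H.~Peters, {\em Structure of partially
hyperbolic H\'enon maps}. J. Eur. Math. Soc. {\bf 23} (2021),
3075--3128.

\bibitem[MF]{MF} J.~N.~Mather and G.~Forni, {\em Action minimizing
orbits in Hamiltonian systems}. In: Transition to chaos in classical and
quantum mechanics, Lecture Notes in Math. {\bf 1589}, Springer, 1994,
92--186.

\bibitem[McM]{McMullen} C.~McMullen, {\em Area and Hausdorff dimension
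of Julia sets of entire functions}. Trans. Amer. Math. Soc. {\bf 300}
(1987), 329--342.

\bibitem[MZ]{MZ} D.~Montgomery and L.~Zippin, {\em Topological
transformation groups}. Interscience, 1955.

\bibitem[Sc]{Schubert} H.~Schubert, {\em Area of Fatou sets of
trigonometric functions}. Proc. Amer. Math. Soc. {\bf 136} (2008),
1251--1259.

\bibitem[Sh]{Shudo} A.~Shudo, {\em Chaos and quantum tunneling}.
arXiv:2604.12926.

\bibitem[SII]{SII} A.~Shudo, Y.~Ishii and K.~S.~Ikeda, {\em Julia set
describes quantum tunnelling in the presence of chaos}. J. Phys. A
{\bf 35} (2002), L225--L231.

\bibitem[U]{Ushiki} S.~Ushiki, {\em Sur les liaisons-cols des syst\`emes
dynamiques analytiques}. C. R. Acad. Sci. Paris S\'er. A {\bf 291}
(1980), 447--449.

\end{thebibliography}

\end{document}
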